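\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{NaC}{Notation and Convention}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bA}{\mathbb A}
\newcommand{\vac}{\mathbf 1}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sX}{\mathsf X}
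\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\rk}{rk}

\title{Derived Hall vertex algebras for $3$-Calabi--Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to a $3$-Calabi--Yau category with strong orientation data a nonlocal vertex algebra, built on the Donaldson--Thomas homology of the stack of all objects. No $t$-structure is chosen, so the result is a derived invariant and a cohomological counterpart of To\"en's derived Hall algebra. We prove that every Bridgeland stability condition with open and bounded semistable loci gives a Poincar\'e--Birkhoff--Witt decomposition of it, indexed by all real phases. This yields canonical wall-crossing isomorphisms between any two such stability conditions. We also show that the Kinjo--Park--Safronov Hall product for semistable sheaves on a projective Calabi--Yau threefold is a regularized vertex product. With coefficients of characteristic two no orientation is needed, and the results apply to every projective Calabi--Yau threefold.
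\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Hall algebras without a heart}

Harvey and Moore \cite{HM} proposed that the BPS states of a Calabi--Yau threefold form an algebra. Kontsevich and Soibelman \cite{KS11} modelled it by the cohomological Hall algebra (CoHA) of a quiver with potential, and Kinjo, Park and Safronov \cite{KPS} extended the CoHA to $3$-Calabi--Yau categories.

The input of \cite{KPS} is more than the category. It includes a $\Theta$-reductive $1$-Artin substack of the moduli of objects, such as the stack of coherent sheaves or of semistable objects of one phase. This substack varies with the stability condition, is not preserved by derived equivalences, and cannot contain both a nonzero object $E$ and its antiparticle $E[1]$. For point counts, the dependence on a heart is removed by To\"en's derived Hall algebra \cite{Toe}, whose motivic form underlies the wall-crossing formula of \cite{KS08}. The direct cohomological analogue is not available, because maps $A\to E$ in a derived category do not form a proper space over which one could integrate.

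We show that a cohomological analogue exists as a vertex algebra. Let $\cC$ be a dg category of finite type over $\mathbb C$ with a $3$-Calabi--Yau structure. We assume throughout that $\cC$ is of one of the following two kinds.
\begin{itemize}
\item $\cC=\Perf(X)$ for a smooth quasi-projective Calabi--Yau threefold $X$.
\item $\cC=\Perf(A)$ for a dg algebra or dg category $A$ built from finitely many cells. This includes Ginzburg algebras of quivers with potential, and local systems on closed oriented $3$-manifolds.
\end{itemize}
Let $\cD$ be the category of pseudo-perfect $\cC$-modules; for projective $X$ it is $D^b(X)$. Let $\fM$ be the stack of \emph{all} objects of $\cD$ \cite{TV}. It is a higher stack, and an orientation gives it a Donaldson--Thomas perverse sheaf $\varphi$ \cite{KKPS}, with coefficients in a field $k$. Put
\[
V=H_c^\bullet(\fM,\varphi).
\]

\begin{maintheorem}\label{thmA}
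Assume that $\operatorname{char}k=2$, or that $\fM$ has strong orientation data (Definition \ref{def:ori}). Then $V$ has a canonical structure of nonlocal vertex algebra
\[
\sY(-,z)\colon V\otimes V\longrightarrow V(\!(z)\!).
\]
It is natural under Calabi--Yau equivalences, which must respect the orientation data if $\operatorname{char}k\ne2$.
\end{maintheorem}

We keep the hypothesis of Theorem \ref{thmA} for the rest of the paper. Birational projective Calabi--Yau threefolds are derived equivalent \cite{Bri02}, so for $k=\mathbb F_2$ they have isomorphic vertex algebras. Particles and antiparticles do annihilate in $V$: a spherical object and its shift give classes $v,\bar v$ with $\sY(v,z)\bar v=z^{-1}\vac+O(1)$; see Example \ref{ex:sph}.

\subsection*{Stability conditions}

Let $\sigma=(Z,\cP)$ be a stability condition \cite{Bri07} on $\cD$, with the support property for a lattice of classes that are locally constant in families. We call $\sigma$ \emph{admissible} if the semistable objects of each class $\alpha$ and phase $\theta$ form a quasi-compact open substack $\fM^\theta_\alpha\subset\fM$. King stability for quivers with potential gives examples. Admissible stability conditions exist on every projective Calabi--Yau threefold by \cite{Li,LLL}. Put
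\[
V^\theta_\sigma=k\vac\oplus\bigoplus_{\alpha\ne0}H_c^\bullet(\fM^\theta_\alpha,\varphi).
\]
The \emph{normally ordered product} ${:}ab{:}$ is the constant term of $\sY(a,z)b$. Longer products are bracketed from the right.

\begin{maintheorem}\label{thmB}
Let $\sigma$ be admissible. The normally ordered product, taken in order of increasing phase, is an isomorphism of vector spaces
\[
m_\sigma\colon\bigotimes_{\theta\in\mathbb R}V^\theta_\sigma\xrightarrow{\ \cong\ }V,
\]
where almost all tensor factors are $\vac$. For every interval $I\subset\mathbb R$, the objects of $\cP(I)$ form an open substack $\fM^I$, the space $H_c^\bullet(\fM^I,\varphi)$ is a vertex subalgebra of $V$, and $m_\sigma$ identifies it with $\bigotimes_{\theta\in I}V^\theta_\sigma$.
\end{maintheorem}

Thus the Donaldson--Thomas homologies of semistable objects, for all admissible $\sigma$ and all phases, are subspaces of one space. For any two admissible stability conditions we obtain an isomorphism
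\[
W_{\sigma',\sigma}=m_{\sigma'}^{-1}\circ m_\sigma\colon\bigotimes_\theta V_\sigma^\theta\xrightarrow{\ \cong\ }\bigotimes_\theta V_{\sigma'}^\theta,
\qquad W_{\sigma'',\sigma'}\circ W_{\sigma',\sigma}=W_{\sigma'',\sigma}.
\]
No path from $\sigma$ to $\sigma'$ is used, so they may lie in different components of the stability manifold. If $\cP_\sigma(I)=\cP_{\sigma'}(I')$, then $W_{\sigma',\sigma}$ matches the tensor products over $I$ and $I'$. For intervals of length less than one, this lifts the Kontsevich--Soibelman wall-crossing formula to vector spaces.

\subsection*{The Hall product}

Let $X$ be projective, and let $\fA\subset\fM$ be the stack of Gieseker semistable sheaves with a fixed reduced Hilbert polynomial. Let $*$ be the Hall product of \cite{KPS} on $H^\bullet(\fA,\varphi)$. Fix classes $\alpha,\beta$, and set $U(E)=H^0(E(m))$ with $m\gg0$. Let $e(z)=\sum_i c_i(U)z^{\rk U-i}$ be the Chern polynomial of $U$ on $\fA_\alpha$.

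\begin{maintheorem}\label{thmC}
For $\gamma=\alpha,\beta,\alpha+\beta$ there are maps $[-]_N\colon H^\bullet(\fA_\gamma,\varphi)\to H_c^\bullet(\fA_\gamma,\varphi)$, injective in any given degree for $N\gg0$, with the following property. For every $N$ and all $l\gg N$,
\[
[a*b]_N=\sY\bigl(e(z)^{\,l-N}\cap[a]_l,\,z\bigr)[b]_N\,\Big|_{z=0},
\]
and the series on the right has no pole.
\end{maintheorem}

The formula holds in the vertex algebra $H_c^\bullet(\fA,\varphi)$, which maps to $V$. By Theorem \ref{thmB}, this map is injective in each class $\gamma$ for which $\fA_\gamma$ is a semistable locus of an admissible stability condition.

\subsection*{Scope}

We do not prove that strong orientation data exist. For $\operatorname{char}k\ne2$ our results are therefore conditional on such data, as is \cite[Theorem A]{KPS}, and we need the data on all of $\fM$. We do not claim a locality axiom for $V$. Theorem \ref{thmC} uses the framing functor $U$, and we do not prove it for an arbitrary Bridgeland phase.

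\subsection*{Related work}

Vertex algebras on the ordinary homology of moduli stacks are due to Joyce \cite{Joy}; see also \cite{Bu}. Their relation to CoHAs was studied in \cite{Lat,DoM}. With vanishing cycle coefficients, there are Davison's localized coproduct \cite{Dav} and the vertex coproducts of Liu \cite{Liu} and of Jindal, Kaubrys and Latyntsev \cite{JKL}. These concern the abelian category of representations of a quiver with potential, where the moduli stack is a global critical locus. Our product extends this type of formula to the whole derived category and needs no global potential.

Davison and Meinhardt \cite{DM} proved cohomological wall-crossing for quivers with potential inside a fixed heart. For projective threefolds, Descombes \cite{Des} derived the wall-crossing formula for intervals of length less than one from hyperbolic localization and Halpern-Leistner's $\Theta$-stratifications \cite{HL}. The splitting in the proof of Theorem \ref{thmB} is in the tradition of Atiyah--Bott \cite{AB} and of stable envelopes \cite{MO}. The framed moduli spaces in Theorem \ref{thmC} are those of Joyce and Song \cite{JS}, with several sections. The sheaf-theoretic input is the integral isomorphism of \cite{KPS,Des}. Section \ref{sec:DT} only transports it to $\fM$ by descent.

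\begin{NaC}\
\begin{itemize}
\item Schemes are of finite type over $\mathbb C$. Stacks are classical higher stacks, covered by open higher Artin stacks of finite type. We use the six operations on them as in \cite{Kha,KKPS}.
\item The paper \cite{KPS} uses rational coefficients. The results we quote from it rest on base change, Braden's theorem and the Thom--Sebastiani theorem, and their proofs apply over any field $k$.
\item We write $\chi(E,F)=\sum_i(-1)^i\dim\Ext^i(E,F)$. The vertex product has degree $-\chi$, with $z$ of degree $2$. Koszul signs are those of the twisted tensor product in \cite[\S8.2]{KPS}, and are suppressed.
\item A \emph{nonlocal vertex algebra} (cf.\ \cite{BK}) is a triple $(V,\vac,\sY)$ with $\sY(\vac,z)b=b$ and $\sY(a,z)\vac\in a+zV[\![z]\!]$, such that for all $a,b,c$ there is $N$ with
\[
(z+w)^N\,\sY(a,z+w)\sY(b,w)c=(z+w)^N\,\sY(\sY(a,z)b,w)c.
\]
\item The $*$-pullback of a coefficient sheaf is often left out of the notation.
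\end{itemize}
\end{NaC}

\section{Charts on the moduli of objects}

The purpose of this section is to reduce the geometry of $\fM$ to that of affine schemes with torus actions. For two families $E,F$ of objects of $\cD$, the complex $\RHom(E,F)$ is perfect on the base, since $\cC$ is smooth.

\subsection{Linear stacks}

A perfect complex $N$ on $S$ has a total space $\Tot(N)$, whose sections are the maps $\cO\to N$. If $N$ has amplitude in degrees $\le0$, we call $\Tot(N)$ a vector bundle stack. A morphism $q$ is \emph{elementary} if it is a finite composite of torsors under vector bundle stacks. Such a $q$ is smooth with contractible fibres, and $q_!q^!\cong\mathrm{id}\cong q_*q^*$.

Suppose that $N$ is represented by a bounded complex of vector bundles $N^\bullet$. Then
\[
Z^0(N^\bullet)=\ker(N^0\to N^1)
\]
is affine over $S$. The map $Z^0(N^\bullet)\to\Tot(N)$ is elementary, being a torsor under $\Tot(N^{<0}[-1])$.

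\subsection{Cone charts}

Let $\fF_n$ be the stack of sequences $0=E_0\to E_1\to\dots\to E_n$, and let $A_i$ be the cone of $E_{i-1}\to E_i$. We have maps
\[
\fM^n\xleftarrow{\ \gr\ }\fF_n\xrightarrow{\ \ev\ }\fM,\qquad\gr=(A_1,\dots,A_n),\quad\ev=E_n.
\]
Let $T=\Gm^n$, with characters $z_1,\dots,z_n$. We call $z_i-z_j$ a \emph{positive root} if $i<j$. Attracting and repelling loci refer to the cocharacter $(n,\dots,1)$.

Let $S\to\fM^n$ be a map from an affine scheme. Giving $A_i$ the weight $z_i$ extends it to $S\times BT\to\fM^n$. Hence $T$ acts on $\fF_S=S\times_{\fM^n}\fF_n$, and $\ev$ descends to $[\fF_S/T]$. The stack $\fF_S$ is a tower of the linear stacks $\Tot(\RHom(A_j,E_{j-1})[1])$, whose weights along $S$ are positive roots.

\begin{defin}
A \emph{cone} $p\colon C\to S$ is a closed $T$-stable subscheme, containing the zero section $s\colon S\to C$, of a vector bundle whose weights are positive roots. A \emph{cone chart} is a cone with a smooth equivariant $S$-morphism $q\colon C\to\fF_S$. We write $T_q$ for the relative tangent complex of $q$ along $S$, and $d_q$ for its rank.
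\end{defin}

For an equivariant constructible complex $G$ on a cone, the contraction lemma \cite[\S7.1]{KPS} gives $s^!G\cong p_!G$ and $p_*G\cong s^*G$.

\begin{lem}\label{lem:cone}\
\begin{enumerate}
\item There is a cone chart for which $q$ is elementary.
\item A smooth equivariant map of cones $h\colon C'\to C$ is isomorphic to the projection $C\times_SW\to C$, where $W$ is the vector bundle $T_h|_S$.
\item If $C$ is as in \textup{(1)} and $C'$ is any cone chart, some cone chart maps smoothly and equivariantly to both, over $\fF_S$.
\item For any cone chart and any complex $G$ on $[\fF_S/T]$, the trace map $p_!q^*G[2d_q]\to\gr_!G$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
An equivariant perfect complex $N$ on a cone is an iterated extension of the pullbacks of the weight summands of $N|_S$, by the graded Nakayama lemma. As the cone is affine, $N$ is represented by a complex of bundles pulled back from $S$, with the same weights as $N|_S$. Replacing each step of the tower $\fF_S$ by $Z^0$ of such a complex proves (1).

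For (2), $W^\vee$ is the conormal bundle of $S$ in $h^{-1}(S)$. Lift it equivariantly to the ideal of $S$ in $\cO(C')$. This gives a map $C'\to C\times_SW$ that is \'etale along $S$. It is then an isomorphism on completions along $S$, hence on each weight space of functions.

For (3), the projection $C'\times_{\fF_S}C\to C'$ is elementary. An equivariant torsor under a vector bundle stack on an affine $T$-scheme is trivial. So we can go up the tower, at each step pulling back the next torsor, writing it as $\Tot(N^\bullet)$ with $N^{>0}=0$, and replacing it by $N^0$. The result is a cone that is smooth over $C'\times_{\fF_S}C$.

Part (4) is clear for elementary $q$. The general case follows from (2) and (3), since trace maps are compatible with composition.
\end{proof}

\subsection{Equivariant charts}

\begin{defin}
An \emph{$n$-chart} is an affine $T$-scheme $Y$ with an equivariant family of objects such that:
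\begin{itemize}
\item the classifying map $Y\to\fM$ is smooth;
\item $\cO(Y)$ is generated by eigenfunctions with weights $z_i-z_j$, where $i=j$ is allowed;
\item on the fixed locus $Y^0$, the family has only the weights $z_1,\dots,z_n$.
\end{itemize}
We write $Y^+$ and $Y^-$ for the attracting and repelling loci.
\end{defin}

\begin{lem}\label{lem:chart}\
\begin{enumerate}
\item For an $n$-chart, $Y^0\to\fM^n$ is smooth and $Y^+\to\fF_{Y^0}$ is a cone chart. Their relative tangent complexes along $Y^0$ are the parts of $T_{Y/\fM}$ of zero and positive weight.
\item Every point of $\fM^n$ lies in the image of some $Y^0$.
\item Given two $n$-charts and a point of $Y_1^0\times_{\fM^n}Y_2^0$, there is an $n$-chart, smooth and equivariant over $Y_1\times_\fM Y_2$, whose fixed locus hits that point.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The stacks $\fM^n$ and $\fF_n$ are open in the stacks of maps to $\fM$ from $B\Gm$ and from $[\bA^1/\Gm]$ \cite[\S8.5]{KPS}. These two sources have no higher quasi-coherent cohomology, and $T_{Y/\fM}$ has amplitude $\le0$. So the infinitesimal lifting problems for both maps are unobstructed. Their tangent complexes are the invariant sections of $T_{Y/\fM}$ over $B\Gm$, and the sections over $[\bA^1/\Gm]$ that vanish at the origin.

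(2) Let $E=\bigoplus A_i$, with $A_i$ of weight $z_i$. First let $\cC=\Perf(A)$. Since $A$ is cofibrant, each $A_i$ is represented by a dg module structure on its cohomology. Let $Y$ be the affine scheme of all differentials and compatible $A$-module structures on the graded vector space $H^\bullet(E)$. Its coordinates are matrix entries, so they have the required weights. Along a nilpotent extension of affine bases, any lift of the underlying perfect complex is represented by a lift of the differential. Any lift of the module structure can then be made strict, because $A$ is cofibrant and the map of endomorphism dg algebras is surjective. Hence $Y\to\fM$ is smooth.

Now let $\cC=\Perf(X)$. Compactifying, we may assume that $X$ is smooth and projective; the Calabi--Yau condition plays no role here. Let $E$ have cohomology in degrees $[a,b]$. If $a=b$, use a standard affine chart of a Quot scheme. Otherwise take $m\gg0$ and the evaluation map
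\[
P=H^b(X,E(m))\otimes\cO(-m)[-b]\longrightarrow E.
\]
Its cone $E'$ lies in degrees $[a,b-1]$, so by induction it has an $n$-chart $Y'$. The stack of objects with a map from $P$ is smooth over $\fM$ near this point, because $\RHom(P,E)$ lies in degrees $\le0$. The same stack is $\Tot(\RHom(E',P)[1])$ over the stack of cones $E'$. After shrinking $Y'$, represent this complex by an equivariant complex that is minimal at the given fixed point. Its weights are then of the form $z_i-z_j$, and an invariant affine open subset of $Z^0$ is an $n$-chart at $E$.

(3) If $E_1,E_2$ are the two families, then $Y_1\times_\fM Y_2$ is open in $\Tot(\RHom(E_1,E_2))$ over $Y_1\times Y_2$. Take $Z^0$ of a minimal equivariant model, and shrink.
\end{proof}

The proof of (3) applies equally to equivariant charts of $\fM\times\fM$.

\subsection{Affine approximation}

The next lemma is an algebraic version of Milnor's join construction. It replaces the Borel construction, which is not available for $\fM$.

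\begin{lem}\label{lem:approx}
Let $\fU\subset\fM$ be a quasi-compact open substack, $S\to\fU$ a map from an affine scheme, and $N$ an integer. There is a factorization $S\to S'\to\fU$, with $S'$ affine, such that $H^i(\fU,G)\cong H^i(S',G)$ for all $i\le N$ and all constructible complexes $G$ in degrees $\ge0$.
\end{lem}

\begin{proof}
Choose a smooth surjection $\pi\colon Y\to\fU$ with $Y$ affine. The stalks of $\pi_!\pi^!k$ are the homologies of the fibres, which are nonempty. So $K=\operatorname{cone}(\pi_!\pi^!k\to k)$ lies in degrees $\le-1$. For a complex $L$ on $\fU$, put
\[
\Phi(S,L)=\operatorname{fib}\bigl(\RHom_\fU(L,G)\to\RHom_S(L,G)\bigr).
\]

The stack $S\times_\fU Y$ is open in a linear stack over $S\times Y$. Using $Z^0$ and then Jouanolou's trick, we find an elementary map $R\to S\times_\fU Y$ with $R$ affine. Embed $R$ in some $\bA^r$, and form the pushout along closed immersions
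\[
S^\sharp=(S\times\bA^r)\sqcup_R(Y\times\bA^r).
\]
This is an affine scheme of finite type. Perfect complexes glue along such pushouts \cite[\S16.2]{SAG}, so we get maps $S\to S^\sharp\to\fU$.

By Mayer--Vietoris, $\Phi(S^\sharp,L)$ is the total fibre of $\RHom(L,G)$ over the square with vertices $\fU$, $Y$, $S$ and $S\times_\fU Y$. We have $\RHom_Y(L,G)=\RHom_\fU(\pi_!\pi^!k\otimes L,G)$, and likewise after base change to $S$. Therefore
\[
\Phi(S^\sharp,L)\cong\Phi(S,K\otimes L).
\]
Repeating the construction $N+2$ times gives $S'$ with $\Phi(S',k)\cong\Phi(S,K^{\otimes(N+2)})$. This complex lies in degrees $\ge N+2$.
\end{proof}

\section{Donaldson--Thomas perverse sheaves}\label{sec:DT}

In this section we recall the integral isomorphism for schemes and descend it to $\fM$.

The derived enhancement of $\fM$ has a $(-1)$-shifted symplectic form that is additive under direct sums \cite{BD}, \cite[\S8.3]{KPS}. Every scheme $Y$ smooth over $\fM$ inherits a d-critical structure \cite{KKPS}. An \emph{orientation} of $\fM$ is a family of orientations $o_Y$, compatible with pullback along smooth maps over $\fM$. The perverse sheaves $\varphi_Y$ of \cite{BBDJS}, \cite[\S4.2]{KPS} then descend to a perverse sheaf $\varphi$ on $\fM$ with $\varphi|_Y[\dim Y/\fM]\cong\varphi_Y$. We write $\psi=\mathbb D\varphi$. It is isomorphic to $\varphi$, but it is convenient to keep the two apart.

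\begin{thm}[{\cite[\S\S6.5, 7.3]{KPS}, \cite{Des}}]\label{thm:KPS}
Let $Y$ be an oriented affine d-critical scheme with a $\Gm$-action preserving the d-critical structure. Let $Y^0\xleftarrow{p}Y^+\xrightarrow{i}Y$ be the attractor correspondence. Then $Y^0$ is d-critical and has a localized orientation, and there is an isomorphism
\[
\varphi_{Y^0}[I_Y]\cong p_*i^!\varphi_Y,\qquad I_Y(y)=\dim(T_yY)^+-\dim(T_yY)^-.
\]
It is the identity for the trivial action. It is compatible with smooth equivariant maps and with the Thom--Sebastiani isomorphism. For two commuting actions, the two iterated isomorphisms agree near any fixed point at which no tangent weight $(m,l)$ has $ml<0$.
\end{thm}

A $3$-chart is a $2$-chart in two ways, through the cocharacters $(1,0,0)$ and $(1,1,0)$. The positive roots have weights $(1,0)$, $(0,1)$ and $(1,1)$ for this pair, so the last condition of the theorem holds.

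\begin{defin}\label{def:ori}
\emph{Strong orientation data} on $\fM$ consist of an orientation $o$, a trivialization of $o$ at the zero object, and for every $2$-chart $Y$ an isomorphism between the localized orientation of $Y^0$ and the pullback of $o\boxtimes o$. These isomorphisms must be compatible with smooth maps of charts, and unital when one summand is zero. For every $3$-chart, the two resulting identifications of the localized orientation with $o\boxtimes o\boxtimes o$ must agree.
\end{defin}

This is the notion of \cite[\S8.1]{KPS}, expressed in charts; for $1$-Artin substacks the translation is \cite[\S6.5]{KPS}. Orientations enter $\varphi_Y$ and Theorem \ref{thm:KPS} only through local systems with structure group $\{\pm1\}$. If $\operatorname{char}k=2$ these are canonically trivial, and no data are needed.

\begin{prop}\label{prop:zeta}
There are isomorphisms of complexes on $\fM^n$
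\[
\zeta_n\colon\gr_!\ev^*\psi\cong\psi^{\boxtimes n}\Bigl[-\sum_{i<j}\chi(A_i,A_j)\Bigr].
\]
They are unital, and $\zeta_{m+n}=(\zeta_m\boxtimes\zeta_n)\circ\zeta_2$ under base change for $\fF_{m+n}=(\fF_m\times\fF_n)\times_{\fM^2}\fF_2$.
\end{prop}

\begin{proof}
Let $Y$ be a $2$-chart, and let $d_0,d_+,d_-$ be the ranks of the weight parts of $T_{Y/\fM}$. Lemmas \ref{lem:chart}(1) and \ref{lem:cone}(4), followed by the Verdier dual of Theorem \ref{thm:KPS} and the orientation data, give
\[
(\gr_!\ev^*\psi)|_{Y^0}\cong p_!i^*(\psi|_Y)[2d_+]\cong\mathbb D\varphi_{Y^0}[d_+-d_--d_0-I_Y]\cong(\psi\boxtimes\psi)|_{Y^0}[d_+-d_--I_Y].
\]
The integer $I_Y-d_++d_-$ is the positive rank minus the negative rank of $\tau^{\le0}(\RHom(E,E)[1])$, where $E=A_1\oplus A_2$. By Serre duality it equals $\rk\RHom(A_2,A_1)[1]=\chi(A_1,A_2)$.

By Lemma \ref{lem:chart}(2), both sides of $\zeta_2$ are therefore perverse up to the same shift. Morphisms between them can then be constructed and compared smooth locally. The isomorphisms above are compatible with smooth maps of charts, because trace maps, Theorem \ref{thm:KPS} and the orientation data are. By Lemma \ref{lem:chart}(3) they agree on overlaps, and so they glue to $\zeta_2$. It is unital.

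On a $3$-chart, $Y^+$ is the iterated attracting locus for the two cocharacters, in either order: each of these is cut out by the generators of $\cO(Y)$ that vanish on $Y^+$. The trace map of $Y^+\to\fF_{Y^0}$ is the composite of the traces of the two steps. The intermediate fixed locus is an equivariant chart of $\fM^2$. Comparing it with a product of charts, and using the compatibility with Thom--Sebastiani, identifies its localization isomorphism with $\zeta_2\boxtimes\mathrm{id}$ or $\mathrm{id}\boxtimes\zeta_2$. So the two bracketings of $\zeta_3$ agree, by the last part of Theorem \ref{thm:KPS} and Definition \ref{def:ori}. Hence all bracketings define the same $\zeta_n$.
\end{proof}

On a $1$-Artin substack, $\zeta_2$ is Verdier dual to the integral isomorphism of \cite[\S8.2]{KPS}, since both are glued from Theorem \ref{thm:KPS} in the same way.

\section{The vertex algebra}

Here we construct $n$-point functions on $V$ and prove Theorem \ref{thmA}.

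For a quasi-compact open $\fU\subset\fM$, the groups $H^i(\fU,\psi)$ are finite-dimensional, and $V(\fU)=H_c^\bullet(\fU,\varphi)$ is their graded dual. For a general open substack, $V(\fU)$ is the colimit over its quasi-compact open substacks. By Lemma \ref{lem:approx}, every element of $V(\fU)$ is represented by a functional on $H^\bullet(S,\psi)$ for some affine $S\to\fU$. Applying the lemma to $S_1\sqcup S_2$ shows that any two representatives become equal on a third affine scheme.

\subsection{Correlation functions}

Let $S\to\fM^n$ be affine and let $q\colon C\to\fF_S$ be a cone chart. Since $\psi$ is perverse and $\Gm$ is connected, the pullbacks of $\psi$ along the twisting map and the projection $\fM\times B\Gm\to\fM$ are canonically isomorphic. Thus $H_T^\bullet(S,\psi^{\boxtimes n})=H^\bullet(S,\psi^{\boxtimes n})[z_1,\dots,z_n]$. Consider the maps
\begin{equation}\label{eq:two}
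H^\bullet(S,\psi^{\boxtimes n})[z_1,\dots,z_n]\xleftarrow[\ \cong\ ]{\ \vartheta\ }H^\bullet_{T,S}(C,\ev^*\psi)\xrightarrow{\ c\ }H_T^\bullet(C,\ev^*\psi).
\end{equation}
The middle term is cohomology with supports in $S$, and $c$ forgets the supports. The isomorphism $\vartheta$ is the composite of the contraction lemma, the trace of Lemma \ref{lem:cone}(4), and $\zeta_n$. It lowers degrees by $2d_q+\sum_{i<j}\chi(A_i,A_j)$.

Let $\delta=\prod_{i<j}(z_i-z_j)$. The scheme $C\setminus S$ is covered by finitely many invariant open sets, on each of which some eigenfunction of root weight is invertible. That root vanishes in the equivariant cohomology of the open set. Hence $\delta$ is nilpotent on $C\setminus S$, and a fixed power of $\delta$ kills the kernel and cokernel of $c$. The weights of $T_q$ are roots and its ordinary Chern classes are nilpotent, so its equivariant Euler class $\mathrm{eu}(T_q)$ is a unit after inverting $\delta$. For $y\in H^\bullet(\fM,\psi)$, define
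\begin{equation}\label{eq:Delta}
\Delta_S(y)=\mathrm{eu}(T_q)\cdot\vartheta c^{-1}(\ev^*y)\in H^\bullet(S,\psi^{\boxtimes n})[z_1,\dots,z_n,\delta^{-1}].
\end{equation}

\begin{lem}
The class $\Delta_S(y)$ is independent of the cone chart and compatible with pullback in $S$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:cone}, it is enough to compare $C$ with $C'=C\times_SW$. Given a class $x$ on $C$ with supports in $S$, let $x'$ be its product with the Thom class of $W$. Then $\vartheta'(x')=\vartheta(x)$ and $c'(x')=\mathrm{eu}(W)c(x)$. The factor $\mathrm{eu}(W)$ cancels in \eqref{eq:Delta}, because $\mathrm{eu}(T_{q'})=\mathrm{eu}(T_q)\,\mathrm{eu}(W)$. Cone charts pull back along maps of affine schemes, and both maps in \eqref{eq:two} commute with pullback.
\end{proof}

Let $v_1,\dots,v_n\in V$ be represented on $S_1,\dots,S_n$, and put $S=\prod S_i$. Define
\[
\sX(v_1,\dots,v_n;z_1,\dots,z_n)\in V[\![z_1,\dots,z_n]\!][\delta^{-1}],\qquad\langle y,\sX\rangle=\langle\Delta_S(y),v_1\otimes\dots\otimes v_n\rangle.
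\]
This makes sense for two reasons. The order of the pole is bounded independently of $y$. Also, if an open $\fU\subset\fM$ contains the direct sums parametrized by $S$, then it contains the image of $C$, since $C$ contracts onto $S$. So $\Delta_S(y)$ depends only on $y|_\fU$, and the coefficients of $\sX$ are defined in $V(\fU)$. By the lemma, $\sX$ does not depend on the representatives.

\begin{prop}\label{prop:expand}
Let $0<m<n$. Put $z_i=u+x_i$ for $i\le m$ and $z_i=u'+x_i$ for $i>m$. The expansion of $\sX(v_1,\dots,v_n;z)$ in the region $|x_i|\ll|u-u'|$ is
\[
\sX\bigl(\sX(v_1,\dots,v_m;x_1,\dots,x_m),\ \sX(v_{m+1},\dots,v_n;x_{m+1},\dots,x_n);\ u,u'\bigr).
\]
\end{prop}

\begin{proof}
Choose elementary cone charts for the two blocks. Let $q_B\colon B\to\fF_m\times\fF_{n-m}$ be their product; it is a cone over $S$ and carries the two total objects $E',E''$. Let $C$ be $Z^0$ of an equivariant model of $\RHom(E'',E')[1]$ on $B$, and let $q'\colon C\to B\times_{\fM^2}\fF_2$ be the natural map. Then $C$ is a cone chart for $\fF_S$, and $\mathrm{eu}(T_q)=\mathrm{eu}(T_{q_B})\,\mathrm{eu}(T_{q'})$.

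Work equivariantly for $\widetilde T=T\times\Gm^2$, with parameters $x_i,u,u'$. The map $c$ factors as
\[
H^\bullet_{\widetilde T,S}(C,\ev^*\psi)\longrightarrow H^\bullet_{\widetilde T,B}(C,\ev^*\psi)\xrightarrow{\ c'\ }H_{\widetilde T}^\bullet(C,\ev^*\psi).
\]
The contraction of $C$ onto $B$, the trace of $q'$ and $\zeta_2$ give an isomorphism $\vartheta'$ of the first arrow with
\[
c_B\colon H^\bullet_{\widetilde T,S}(B,\psi\boxtimes\psi)\to H^\bullet_{\widetilde T}(B,\psi\boxtimes\psi).
\]
By Proposition \ref{prop:zeta}, $\vartheta=\vartheta_B\vartheta'$. Consequently
\begin{equation}\label{eq:factor}
\Delta_S(y)=\mathrm{eu}(T_{q_B})\cdot\vartheta_Bc_B^{-1}(y'),\qquad y'=\mathrm{eu}(T_{q'})\cdot\vartheta'c'^{-1}(\ev^*y).
\end{equation}
To define $y'$ one only needs to invert the classes $u-u'+x_i-x_j$ with $i\le m<j$.

Expand $y'$ in powers of $(u-u')^{-1}$. Its coefficients are classes on $[B/T]$, and in any given degree such classes are detected on an affine Borel approximation $B'\to[B/T]$. On $B'$ the $x_i$ are nilpotent, and $C$ pulls back to a cone chart for the pair $(E',E'')$. So the expansion of $y'$ restricts to the two-point class $\Delta_{B'}(y)$. Therefore $y'$ is the pullback along $(E',E'')$ of the series in $H^\bullet(\fM^2,\psi\boxtimes\psi)$ that is transpose to $\sX(-,-;u,u')$. Formula \eqref{eq:factor} applies \eqref{eq:Delta} to this series in each block, which is the assertion.
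\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Put $\sY(a,z)b=\sX(a,b;z,0)$. The zero object is an open point of $\fM$; let $\vac\in V$ be evaluation at it.

If one of the two objects is zero, then $\fF_S=S$. By unitality of $\zeta_2$, the class $\Delta_S(y)$ is then the pullback of $y$ along the twisting map. This gives $\sY(\vac,z)b=b$ and $\sY(a,z)\vac\in a+zV[\![z]\!]$.

By Proposition \ref{prop:expand}, $\sY(a,z_1)\sY(b,z_2)c$ and $\sY(\sY(a,z_1-z_2)b,z_2)c$ are the expansions of
\[
\sX(a,b,c;z_1,z_2,0)\in V[\![z_1,z_2]\!][z_1^{-1},z_2^{-1},(z_1-z_2)^{-1}]
\]
in the regions $|z_2|\ll|z_1|$ and $|z_1-z_2|\ll|z_2|$. Multiply by a power of $z_1$ that clears the pole along $z_1=0$, and put $z_1=z+w$, $z_2=w$. The two expansions then coincide, which is the associativity axiom.

The construction involves no choices, so it is natural. \qed

\medskip
The same construction makes $V(\fU)$ a nonlocal vertex algebra for each open $\fU$ that contains $0$ and is closed under direct sums. The map $V(\fU)\to V$ is a homomorphism.

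\begin{ex}\label{ex:sph}
Let $E$ be spherical, and take $A_1=E$ and $A_2=E[1]$ over a point $S$. Then $\fF_S=\Hom(E,E)=\bA^1$ is the family of cones of the scalar endomorphisms of $E$. The object $E\oplus E[1]$ has one-dimensional $\Ext^1$, and this family is smooth over $\fM$. So $\psi$ is constant of rank one on it. Its points other than the origin map to the zero object. We have $T_q=0$, and $c$ is multiplication by $z$. Suitably normalized stalk functionals $v$ at $E$ and $\bar v$ at $E[1]$ therefore satisfy
\[
\sY(v,z)\bar v=z^{-1}\vac+O(1).
\]
This corresponds to the Heisenberg relation between consecutive shifts of a heart in \cite{Toe}. In particular, $m_\sigma$ does not decompose $V$ as a tensor product of algebras.
\end{ex}

\section{Proof of the Poincar\'e--Birkhoff--Witt theorem}

Fix an admissible stability condition. We filter $\fM$ by a weighted mass, and show that normally ordered products split the resulting long exact sequences.

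\subsection{Harder--Narasimhan strata}

A \emph{type} $\tau$ is a list $(\alpha_1,\theta_1),\dots,(\alpha_n,\theta_n)$ of classes and phases of nonzero semistable objects, with $\theta_1<\dots<\theta_n$. Put $\fZ_\tau=\prod_i\fM_{\alpha_i}^{\theta_i}$. Let $\fF_\tau$ be the restriction of $\fF_n$ to $\fZ_\tau$, and let $\fF^-_\tau$ be the analogous stack for the reversed order.

The stack $\fF_\tau^-$ parametrizes Harder--Narasimhan filtrations. Its image $\fS_\tau$ in $\fM$ is constructible. There are countably many types and $\mathbb C$ is uncountable, so a quasi-compact open substack meets only finitely many $\fS_\tau$.

For $i<j$, the complex $\RHom(A_j,A_i)$ on $\fZ_\tau$ has amplitude in degrees $\ge1$. This has two consequences. First, $\fF_\tau^-\to\fM$ is a monomorphism. Second, for affine $S\to\fZ_\tau$ the stack $\fF_S$ is itself a cone.

The mass of an object with Harder--Narasimhan factors $A_i$ is $m_t=\sum_i|Z(A_i)|e^{t\theta_i}$. For every real $t$ and every triangle $E'\to E\to E''$, one has $m_t(E)\le m_t(E')+m_t(E'')$ \cite[Proposition 3.3]{Ike}. As there are countably many types, we can fix $t>0$ such that $m_t$ determines the measure $\sum_i|Z(A_i)|\delta_{\theta_i}$ on $\mathbb R$. Put
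\[
\nu=m_t+m_{-t}.
\]
By the support property, a bound on $\nu$ bounds the number of factors, their classes and their phases. So only finitely many types have $\nu\le r$.

\begin{lem}\label{lem:mass}
For a point of $\fF_\tau$ with total object $E$, we have $\nu(E)\le\nu(\tau)$. Equality holds only if the filtration is split.
\end{lem}

\begin{proof}
The inequality follows from the triangle inequality for $\pm t$. In the case of equality, $m_t(E)=m_t(\tau)$. The highest Harder--Narasimhan factor $A'$ of $E$ then has phase $\theta_n$, and $Z(A')=Z(A_n)$.

Let $K$ be the kernel of $A'\to E\to A_n$ in the abelian category $\cP(\theta_n)$. The map $K\to E$ factors through $E_{n-1}$, whose phases are less than $\theta_n$, so it is zero. Since $\Hom(K,A')\to\Hom(K,E)$ is injective, $K=0$. Comparing central charges, $A'\to A_n$ is an isomorphism. So the last extension splits, and we conclude by induction on $n$.
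\end{proof}

Call an $n$-chart \emph{adapted} to $\tau$ if $Y^0$ maps to $\fZ_\tau$ and $Y^+\to\fF_{Y^0}$ is an isomorphism.

\begin{lem}\label{lem:adapted}
Every point of $\fZ_\tau$ comes from an adapted chart.
\end{lem}

\begin{proof}
Take an $n$-chart with a fixed point $y$ over the given point, and shrink it so that $Y^0$ maps to $\fZ_\tau$. By Lemma \ref{lem:cone}(2), $Y^+=\fF_{Y^0}\times_{Y^0}W$, and we may assume that $W$ is trivial. Extend the coordinates on $W$ to eigenfunctions $f_1,\dots,f_r$ on $Y$. By Lemma \ref{lem:chart}(1), their differentials are independent on $H^0(T_{Y/\fM}|_y)$. So their common zero locus is smooth over $\fM$ near $y$. An invariant affine neighbourhood of $y$ in it is adapted.
\end{proof}

\begin{prop}\label{prop:strata}
For an interval $I$ and $r\ge0$, the objects of $\cP(I)$ with $\nu\le r$ form a quasi-compact open substack $\fM^I_{\le r}$. The strata in it with $\nu(\tau)=r$ are closed. In a chart adapted to $\tau$, the preimage of $\fS_\tau$ coincides with $Y^-$ near $Y^0$.
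\end{prop}

\begin{proof}
We use the following fact. Let $W\subset Y$ be an irreducible closed invariant subset that contains a fixed point $y$ and is not contained in $Y^-$. Then $W$ contains a point of $Y^+\setminus Y^0$. Indeed, $(W\setminus Y^-)/\Gm\to W/\!\!/\Gm$ is projective and dominant, hence surjective. So some $w\in W\setminus Y^-$ has $y$ in its orbit closure, and $w$ must be attracted to $y$.

Suppose that the closure $\overline{\fS_\rho}$ of a stratum contains an object of $\cP(I)$. Among the types with phases in $I$ whose strata meet $\overline{\fS_\rho}$, let $\tau$ have minimal $\nu$. Degenerating along the Harder--Narasimhan filtration, we see that $\overline{\fS_\rho}$ contains a split object of type $\tau$. Choose an adapted chart with a fixed point $y$ over it.

The points of $Y^+\setminus Y^0$ lie in $\cP(I)$ and have smaller $\nu$, by Lemma \ref{lem:mass}. By minimality they do not map to $\overline{\fS_\rho}$. By the fact above, the preimage of $\overline{\fS_\rho}$ is contained in $Y^-$ near $y$. The preimage of $\fS_\rho$ is dense in it, because smooth maps are open, and $Y^-$ maps to $\fS_\tau$. Hence $\tau=\rho$.

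It follows that the closure of a stratum outside $\cP(I)$ misses $\cP(I)$. Taking $I=\mathbb R$, every other stratum that meets $\overline{\fS_\rho}$ has $\nu>\nu(\rho)$. This proves the first two assertions, since the stratification is locally finite and $\fM^I_{\le r}$ is a finite union of strata. The last assertion is the previous paragraph with $\rho=\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Let $\tau$ have phases in $I$, and put $r=\nu(\tau)$ and $\fU=\fM^I_{\le r}$. By Lemma \ref{lem:mass}, $\ev$ maps $\fF_\tau$ to $\fU$. The preimage of $\fS_\tau$ is the zero section $\fZ_\tau$, and the preimage of any other stratum with $\nu=r$ is empty. Pullback gives a map
\[
b_\tau\colon H^\bullet_{\fS_\tau}(\fU,\psi)\longrightarrow H^\bullet_{\fZ_\tau}(\fF_\tau,\ev^*\psi)\xrightarrow[\ \cong\ ]{\vartheta}H^\bullet(\fZ_\tau,\psi^{\boxtimes n}).
\]

\begin{lem}\label{lem:b}
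The map $b_\tau$ is an isomorphism.
\end{lem}

\begin{proof}
The base change of the monomorphism $i\colon\fF_\tau^-\to\fU$ to an adapted chart contains $Y^-$, and has the same points as $Y^-$ near $Y^0$. Such neighbourhoods cover $\fS_\tau$, since every point of $\fS_\tau$ specializes to a split one. So $i$ is a closed immersion up to nilpotents, and the source of $b_\tau$ is $H^\bullet(\fF_\tau^-,i^!\psi)$.

Let $s$ and $s^-$ be the split sections of $\fF_\tau$ and $\fF_\tau^-$. The first arrow in $b_\tau$ is the composite
\[
H^\bullet(\fF_\tau^-,i^!\psi)\to H^\bullet(\fZ_\tau,(s^-)^*i^!\psi)\to H^\bullet(\fZ_\tau,s^!\ev^*\psi).
\]
The first map is an isomorphism by the contraction lemma, applied on elementary cone charts. The second comes from the exchange morphism $(s^-)^*i^!\psi\to s^!\ev^*\psi$. By Proposition \ref{prop:strata}, its pullback to the fixed locus of an adapted chart is the exchange morphism of $\psi|_Y$ for the square formed by $Y^0$, $Y^+$, $Y^-$ and $Y$. This is an isomorphism by Braden's theorem \cite{Bra,DG}. We conclude by Lemma \ref{lem:adapted}.
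\end{proof}

Let $x\in H^\bullet_{\fS_\tau}(\fU,\psi)$, with image $y\in H^\bullet(\fU,\psi)$. Compute $\Delta_S(y)$ for affine $S\to\fZ_\tau$ using the cone chart $C=\fF_S$. Here $T_q=0$ and $\ev^*y=c(\ev^*x)$. So $\Delta_S(y)$ is a polynomial in the $z_i$, with constant term $b_\tau(x)|_S$. If instead $x$ is supported on another stratum with $\nu=r$, then $\Delta_S(y)=0$.

Let $v_i\in V(\fM^{\theta_i}_{\alpha_i})$. By Proposition \ref{prop:expand}, ${:}v_1\cdots v_n{:}$ is the constant term of the expansion of $\sX(v_1,\dots,v_n;z_1,\dots,z_{n-1},0)$ for $|z_1|\gg\dots\gg|z_{n-1}|$. This constant term is defined in $V(\fU)$, and we have just shown that
\begin{equation}\label{eq:pair}
\langle y,{:}v_1\cdots v_n{:}\rangle=\langle b_\tau(x),v_1\otimes\dots\otimes v_n\rangle.
\end{equation}

Consider the long exact sequence
\[
\cdots\to V(\fM^I_{<r})\to V(\fM^I_{\le r})\to\bigoplus_{\nu(\tau)=r}H^\bullet_{\fS_\tau}(\fU,\psi)^\vee\to\cdots,
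\]
where $\tau$ runs over types with phases in $I$. By \eqref{eq:pair}, Lemma \ref{lem:b} and the K\"unneth formula, normally ordered products map $\bigoplus_\tau\bigotimes_iV(\fM^{\theta_i}_{\alpha_i})$ isomorphically onto the third term. The sequence is therefore short exact, and
\[
V(\fM^I_{\le r})=V(\fM^I_{<r})\oplus\bigoplus_{\nu(\tau)=r}\bigotimes_iV(\fM^{\theta_i}_{\alpha_i}).
\]
The values of $\nu$ form a discrete set starting at $0$, and $\fM^I_{\le0}$ is the zero object. By induction and passage to the colimit, $\bigotimes_{\theta\in I}V^\theta_\sigma\cong V(\fM^I)$. For $I=\mathbb R$ this is $m_\sigma$. The isomorphisms are compatible with enlarging $I$, so the homomorphism $V(\fM^I)\to V$ is injective. \qed

\section{Comparison with the cohomological Hall algebra}

In this section we prove Theorem \ref{thmC}, using Poincar\'e duality on framed moduli spaces. We keep the notation of that theorem. Subobjects are taken in the abelian category of semistable sheaves with the given reduced Hilbert polynomial. The integer $m$ is chosen so that all such sheaves of multiplicity at most that of $\alpha+\beta$ are $m$-regular. On these sheaves $U$ is exact, and vanishes only on zero.

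\subsection{Framed moduli spaces}

Vectors in $U(E)$ \emph{generate} $E$ if they do not all lie in $U(E')$ for a proper subobject $E'$. Let $Q^N_\gamma\subset\Tot_{\fA_\gamma}(U^N)$ be the open substack of sheaves with $N$ generating vectors. It is a projective scheme, the moduli space of stable pairs $\cO(-m)^N\to E$ for a small stability parameter \cite{JS,Lin}. It is smooth over $\fA_\gamma$.

For $a\in H^\bullet(\fA_\gamma,\varphi)$ and $y\in H^\bullet(\fA_\gamma,\psi)$, the product $a\cdot y$ is a Borel--Moore class, which can be pulled back along smooth maps. Define $[a]_N\in V(\fA_\gamma)$ by
\[
\langle y,[a]_N\rangle=\int_{Q_\gamma^N}a\cdot y.
\]

Let $\fF$ be the stack of extensions $0\to A\to E\to B\to0$ with $A\in\fA_\alpha$ and $B\in\fA_\beta$. Let $C$ be the stack of such extensions together with $N$ vectors of $U(E)$ whose images generate $B$. Over $\fB=\fA_\alpha\times Q_\beta^N$, it is the total space of
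\[
\operatorname{cone}\bigl(\RHom(B,A)\to U(A)^N\bigr).
\]
This complex has amplitude $\ge0$, since a map $B\to A$ that kills the generators is zero. Hence $C$ pulls back to a cone chart on every affine scheme over $\fB$, with $T_q=U(A)^N$. Write $e=e(0)$ for the Euler class of $U(A)$.

\begin{lem}\label{lem:nil}
The class $e$ is nilpotent on $C\setminus\fB$, and it acts injectively on $H^\bullet(\fB,\psi\boxtimes\psi)$.
\end{lem}

\begin{proof}
At a point of $C$, let $E'\subset E$ be the subobject generated by the vectors. It surjects onto $B$, and the point lies in the zero section $\fB$ exactly when $E'\cap A=0$. The stabilizer of the point acts trivially on $E'$. So at each point of $C\setminus\fB$, the stabilizer fixes a nonzero vector of $U(A)$.

Stratify $C\setminus\fB$ by finitely many gerbes over affine schemes. After refining the stratification, the invariants in $U(A)$ form a nonzero trivial subbundle on each stratum. Thus $e$ vanishes on each stratum, and so it is nilpotent.

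For a class $w$ on $\fB$, let $w(z)$ be its pullback along the map $\fB\times B\Gm\to\fB$ that twists $A$. If $ew=0$, then $e(z)w(z)=0$. As $e(z)$ is monic, $w(z)=0$, and hence $w=w(0)=0$.
\end{proof}

\begin{prop}\label{prop:inj}
For each $i$, the map $[-]_N$ is injective on $H^i(\fA_\gamma,\varphi)$ when $N\gg0$.
\end{prop}

\begin{proof}
Stratify $\Tot_{\fA_\gamma}(U^N)$ by the class $\beta$ of the subobject generated by the vectors, and write $\gamma=\alpha+\beta$ for the rest of this proof. The locus $\fU$ where this subobject has multiplicity at least that of $\beta$ is open, and the stratum $\fS_\beta$ is closed in it, by properness of Quot schemes. The open stratum is $Q^N_\gamma$.

Suppose that $\alpha\ne0$. Scaling $A$ exhibits $\fB$ as a union of components of the stack of graded points of $\fU$. Its attracting and repelling stacks are $C$ and $\fS_\beta$. Braden's theorem for stacks \cite[Proposition A.1]{KPS} shows, as in Lemma \ref{lem:b}, that pullback is an isomorphism
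\begin{equation}\label{eq:framed}
H^j_{\fS_\beta}(\fU,\psi)\cong H^j_\fB(C,\ev^*\psi)\cong H^{j-\chi(\alpha,\beta)-2N\rk U(A)}(\fB,\psi\boxtimes\psi).
\end{equation}
The kernel of $H^\bullet_\fB(C,\ev^*\psi)\to H^\bullet(C,\ev^*\psi)$ is killed by a power of $e$, so it vanishes by Lemma \ref{lem:nil}. Hence $H^\bullet_{\fS_\beta}(\fU,\psi)\to H^\bullet(\fU,\psi)$ is injective. By the long exact sequences, the restriction $H^\bullet(\fA_\gamma,\psi)\to H^\bullet(Q_\gamma^N,\psi)$ is surjective.

The groups $H^\bullet(\fB,\psi\boxtimes\psi)$ are bounded below independently of $N$. By \eqref{eq:framed}, the restriction is also injective in any fixed degree for $N\gg0$. The same holds for $\varphi\cong\psi$. If $[a]_N=0$, then surjectivity and Poincar\'e duality on $Q^N_\gamma$ give $a|_{Q^N_\gamma}=0$, and so $a=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

It remains to prove the formula. Choose $l\ge N$ with $e^l=0$ on $C\setminus\fB$. For $y\in H^\bullet(\fA_{\alpha+\beta},\psi)$, the class $e^l\ev^*y$ is then the image of some $x\in H^\bullet_\fB(C,\ev^*\psi)$. Put $w=\vartheta(x)$. Twisting $A$ by $B\Gm$ and using \eqref{eq:Delta}, we get
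\[
\Delta_S(y)|_{z_1=z,\,z_2=0}=e(z)^{N-l}\,w(z)
\]
on every affine $S\to\fB$. Taking for $S$ a Jouanolou torsor over $Q_\alpha^l\times Q_\beta^N$ gives
\begin{equation}\label{eq:rhs}
\bigl\langle y,\ \sY\bigl(e(z)^{l-N}\cap[a]_l,z\bigr)[b]_N\bigr\rangle=\int_{Q_\alpha^l\times Q_\beta^N}(a\boxtimes b)\cdot w(z).
\end{equation}
In particular the series has no pole.

We now compute the Hall product. Let $\xi\in H^\bullet(\fF,\ev^!\varphi)$ correspond to $a\boxtimes b$ under the integral isomorphism. By definition \cite[\S8.2]{KPS}, $a*b$ is the pushforward of $\xi$ along the proper map $\ev$.

For $j\ge0$, let $P_j$ parametrize extensions together with $N$ vectors of $U(E)$ and $j$ vectors of $U(A)$ that jointly generate $E$. It is closed in $\fF\times_{\fA}Q^{N+j}_{\alpha+\beta}$, hence proper. It is open in $\Tot_C(U(A)^j)$, hence smooth over $\fF$. The space $P_0$ equals $\fF\times_\fA Q^N_{\alpha+\beta}$, and it is the zero locus in $P_l$ of the tautological section of $U(A)^l$. The projection formula gives
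\[
\langle y,[a*b]_N\rangle=\int_{P_0}\xi\cdot\ev^*y=\int_{P_l}\xi\cdot e^l\,\ev^*y=\int_{P_l}\xi\cdot x.
\]

The class $x$ is supported where $E=A\oplus B$ and the first $N$ vectors lie in $U(B)$. In $P_l$ this locus is $Q^l_\alpha\times Q^N_\beta$. The last integral can therefore be computed on its open neighbourhood $C\times_{\fA_\alpha}Q_\alpha^l\subset P_l$. Integrate first along the fibres of the cone. The map $\vartheta$ is the trace followed by $\zeta_2$, and $\zeta_2$ is Verdier dual to the integral isomorphism that defines $\xi$. Hence
\[
\int_{P_l}\xi\cdot x=\int_{Q_\alpha^l\times Q_\beta^N}(a\boxtimes b)\cdot\vartheta(x).
\]
This is \eqref{eq:rhs} at $z=0$. \qed

\end{document}
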